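\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\qedsymbol}{Q.E.D.}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\DD}{\mathbb D}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\sD}{\mathsf D}
\DeclareMathOperator{\thk}{th}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Pot}{Pot}

\begin{document}

\title{The Hele-Shaw problem in three dimensions:\\
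Analyticity of the singular set and\\
countability of the singular times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Hele-Shaw flow with injection in $\R^3$ has at most countably many singular times. We also extend Sakai's classification of planar singularities to $\R^3$, up to a countable set of points. Outside that set, the singular set is locally a real analytic surface, or a real analytic curve of degenerate points, double points, or cusps. Both results hold for every strictly increasing family of solutions of the obstacle problem, and the second is new for a single solution.
\end{abstract}

\section{Introduction}

Let $D\subset\R^3$ be a bounded open set with smooth boundary, and let $p>0$ be a smooth function on $\partial D$. In the Hele-Shaw problem, fluid is injected through the slot $\partial D$. The pressure $V$ is harmonic in the fluid, equals $p$ on the slot, and vanishes on the free boundary, which advances with speed $|\nabla V|$. In three dimensions these equations describe Darcy flow in a porous medium and electrochemical machining.

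Blank, Korten, and Moore \cite{BKM} constructed a weak solution for all time as a Mesa limit of Stefan problems, starting from a compactly supported saturation $0\le u_I\le1$. Its Baiocchi transform $u^t=\int_0^tV$ solves
\begin{equation}\label{HS}
u^t\ge0,\qquad \Delta u^t=(1-u_I)\chi_{\{u^t>0\}}\ \text{ in }\R^3\setminus\overline D,\qquad u^t=tp\ \text{ on }\partial D .
\end{equation}
They single out the regularity of the free boundary as a main question, and they stress that changes of topology cannot be avoided. One therefore wants to know what the free boundary looks like when it is singular, and how often this happens.

In the plane both questions have strong answers. Sakai \cite{S1,S2} showed by complex analysis that a singular point is degenerate (the contact set is a point or an analytic arc), a double point, or a cusp. Monneau \cite{M} proved generic regularity, Figalli, Ros-Oton, and Serra \cite{FRS} bounded the dimension of the singular times by $1/4$, and Franceschini and Zato\'n \cite{FZ} used Sakai's theorem to show that these times are countable.

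In $\R^3$ much less was known. The singular set can be \emph{covered} by manifolds, which are $C^1$ by Caffarelli \cite{C2}, and $C^{1,1}$ or $C^\infty$ outside lower dimensional sets by \cite{FS,FZ}. These results allow the singular set to be a Cantor set. Such sets do occur for smooth right hand sides \cite{Sch}, so any improvement has to use analyticity. Almost every time is regular by \cite{FRS}, whose estimates bound the dimension of the singular times by $1/2$. (Regularity at almost every time has since been extended to dimensions five and six \cite{Ki,Hu}. For the space-time geometry of the flow with a source, see \cite{CKM}.)

\begin{definition}[Ordered families]
Let $U\subset\R^3$ be open. A family $\{u^t\}$, with $t$ in a subset of $\R$, is \emph{ordered} if
\[
u^t\ge0,\qquad \Delta u^t=\chi_{\{u^t>0\}}\quad\text{in }U,
\]
and if $u^t\le u^{t'}$ for $t<t'$, with strict inequality on $\{u^t>0\}$. We write $K(t)=\{u^t=0\}$, we let $\Sigma(t)$ be the set of singular free boundary points of $u^t$, and we put $\Sigma=\bigcup_t\Sigma(t)$.
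\end{definition}

\begin{definition}[Analytic singular points]\label{types}
A point of $\Sigma(t)$ is \emph{analytic} if, in a neighborhood of it and in some orthonormal coordinates $(x,s,z)$, one of the following holds.
\begin{enumerate}
\item (Degenerate.) $u^t$ is real analytic, and $K(t)=\Sigma(t)$ is a nonsingular analytic curve or surface.
\item (Double.) $K(t)=\{f_-\le s\le f_+\}$, where $f_\pm(x,z)$ are analytic and $f_+-f_-\asymp(x-\gamma(z))^{2k}$.
\item (Cusp.) $K(t)=\{x\ge\gamma(z),\ f_-\le s\le f_+\}$, where $f_\pm(x,z)$ are $C^1$ and $f_+-f_-\asymp(x-\gamma(z))^{2k+1/2}$.
\end{enumerate}
In the last two cases $k\ge1$ is an integer, $\gamma$ is analytic, and $\Sigma(t)=\{x=\gamma(z),\ s=f_\pm\}$ is an analytic curve.
\end{definition}

\begin{theorem}[Main theorem]\label{main}
For every ordered family in $\R^3$ the following hold.
\begin{enumerate}
\item All but countably many points of $\Sigma$ are analytic. In particular, each $\Sigma(t)$ is a real analytic manifold outside a relatively closed countable set.
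\item The set of $t$ with $\Sigma(t)\ne\emptyset$ is at most countable.
\end{enumerate}
\end{theorem}

\begin{corollary}[Hele-Shaw flow]\label{cor}
For all but countably many $t>0$, the free boundary of the solution of \eqref{HS} is an analytic surface outside $\operatorname{supp}u_I$. If $u_I=0$, the exceptional times form a closed countable subset of $(0,\infty)$.
\end{corollary}

\begin{remark}[Scope]
An exceptional set of points is necessary. Near the origin, $\frac12s^2+x^2z^2-s^2(x^2+z^2)+\frac13s^4$ is a solution whose singular set is a pair of crossing lines. We do not describe the free boundary at the exceptional points, and we do not prove that the singular times are locally finite.
\end{remark}

The proof has two parts. The first shows that at all but countably many singular points the solution agrees \emph{to infinite order} with one of the configurations in Definition \ref{types}. It uses the truncated frequency and the dimension reduction for families of \cite{FRS,FZ}, and a three annulus argument in the manner of Simon \cite{Si}. Expansions of a similar kind were obtained for the thin obstacle problem in \cite{FrS}.

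The second part is a unique continuation theorem: agreement to infinite order at one point forces exact agreement nearby. At degenerate points it comes from the positivity of certain Taylor coefficients, as in Pringsheim's theorem. At double points and cusps we use a Newton scheme with counterterms, an idea which goes back to Moser \cite{Mo}, on complex domains that are almost discs. Analyticity of branch sets has been proved in other problems when the frequency is constant along the branch set \cite{Kr}. Here the existence of a curve of singular points is itself the main difficulty.

The paper is organized as follows. Section 2 sets up a partial Legendre transformation. Section 3 reduces the problem to points with two dimensional blowups, and Section 4 proves the expansions of every order. Section 5 treats degenerate points. Section 6 studies the linear problem along an edge, and Section 7 uses it to treat double points and cusps. Section 8 counts the singular times. Section 9 is an appendix with two computations from complex analysis.

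\section{The partial Legendre transformation}

We use the following facts from \cite{C1,C2,KN} (see also \cite{PSU}). Solutions are locally $C^{1,1}$, and their pure second derivatives are at least $-o(1)$ as the distance to the free boundary tends to zero. The free boundary is analytic near regular points. If a solution in $B_1$ is sufficiently close to $\frac12s_+^2$, then in $B_{1/2}$ its free boundary is an analytic graph, and the solution is analytic up to it, with uniform bounds. At a singular point $\xi$, the functions $r^{-2}u(\xi+r\,\cdot)$ converge to a quadratic form $Q\ge0$ with $\Delta Q=1$. We write $\xi\in\Sigma_j$ if $\dim\{Q=0\}=j$. On $\Sigma_2$ one has $u-Q=O(r^{2+c})$ for some $c>0$ \cite{FS}.

Here and below, $O(r^a)$ is a bound on the ball $B_r$ about the point under study, which we usually move to the origin. We write $\|f\|_r$ for the $L^2$ average of $f$ over $B_r$. The \emph{two constants theorem} is the fact that a holomorphic function bounded by $1$ on a domain, and by $\epsilon$ on an open set of real points, is bounded by $\epsilon^\theta$ on each compact subset, with $\theta>0$ depending only on the sets.

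If $v\ge0$ is $C^{1,1}$ and $\Delta v=(1+f)\chi_{\{v>0\}}$, we call $f$ the \emph{residual} of $v$. For any solution $u$,
\begin{equation}\label{kato}
\Delta(u-v)_\pm\ge-|f| .
\end{equation}
Thus $L^2$ bounds for $u-v$ give interior $L^\infty$ bounds.

\begin{lemma}[One time for each point]\label{onetime}
The sets $\Sigma(t)$ are pairwise disjoint.
\end{lemma}
\begin{proof}
Let $\xi\in\Sigma(t)$ and $t'>t$. Near $\xi$ the set $\{u^t>0\}$ contains circular cones arbitrarily close to a half space. In these cones $u^{t'}-u^t$ is positive and harmonic, so it is not $O(r^2)$. Hence $\xi\notin\Sigma(t')$.
\end{proof}

When a point of $\Sigma$ is fixed, $u$ and $K$ will refer to its own time.

\begin{lemma}[Convexity in one direction]
If $0\in\Sigma$ and $Q_{ss}>0$, then $u_{ss}>0$ in $\{u>0\}$ near the origin.
\end{lemma}
\begin{proof}
We use the usual argument for directional monotonicity \cite{PSU}. Put $c=Q_{ss}$. After rescaling, $u_{ss}-cu\ge-c/100$ in $B_1\cap\{u>0\}$. This follows from $C^2$ convergence away from $\{Q=0\}$, and from the lower bound on second derivatives near it. For $\xi_0\in B_{1/2}\cap\{u>0\}$, the function $u_{ss}-cu+c|\xi-\xi_0|^2/6$ is harmonic in $B_{1/4}(\xi_0)\cap\{u>0\}$, and has nonnegative lower limits on the boundary. Hence $u_{ss}(\xi_0)\ge cu(\xi_0)$.
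\end{proof}

For a function $v$ which is convex in $s$ we define, locally,
\[
\hat v(x,y,z)=\min_s\{v(x,s,z)-sy\}+\tfrac12y^2,\qquad\text{so that}\qquad v=\max_y\{\hat v+sy-\tfrac12y^2\}.
\]
Corresponding points are related by $y=v_s$ and $s=y-\hat v_y$. At any point, $\hat v_1-\hat v_2$ lies between the values of $v_1-v_2$ at the two corresponding points, and conversely. So uniform estimates for differences pass freely between the two pictures. We have $\hat v(x,0,z)=\min_sv$. The minimum is attained on a segment with endpoints $-\hat v_y(x,0^\pm,z)$, whose length
\[
\thk\hat v=\hat v_y(x,0^-,z)-\hat v_y(x,0^+,z)
\]
we call the \emph{thickness}. Where $v_{ss}>0$, a computation gives $\Delta v-1=F(\hat v)$ at corresponding points, with
\begin{equation}
F(w)=w_{xx}+w_{zz}+\frac{w_{yy}+w_{xy}^2+w_{yz}^2}{1-w_{yy}} .
\end{equation}
This operator is elliptic where $w_{yy}<1$. We always write $w=\hat u$. Then $w\ge0$ on $\{y=0\}$, and $w$ is an analytic solution of $F(w)=0$ outside $\{y=0,\ w=0\}$.

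\begin{lemma}[Persistence of contact]\label{persist}
There are $\kappa_0,C_0>0$ with the following property. Let $B$ be a ball of radius $\rho$, disjoint from $\{y=0\}$ or centered on it. Let $W$ be continuous in $B$ and $C^2$ up to $\{y=0\}$ from each side, with
\[
|D^2W|\le\kappa_0,\qquad |w-W|+\rho^2|F(W)|\le\tau\le\kappa_0\rho^2 .
\]
Suppose that on $B\cap\{y=0\}$ either (a) $W>\tau$ and $\thk W=0$, or (b) $W=0$ and $\thk W\ge C_0\tau/\rho$.

In case (b), $w=0$ on $\frac12B\cap\{y=0\}$, and $u$ vanishes at the midpoints of the corresponding segments of $W$. In both cases $w$ extends holomorphically, from each side of $\{y=0\}$, to the concentric complex ball of radius $c\rho$, where it is within $C\rho^2$ of an affine function.
\end{lemma}
\begin{proof}
In case (b), let $(x_0,0,z_0)\in\frac12B$. On the ball of radius $\rho/2$ about this point put
\[
\widetilde W=W+4\tau\rho^{-2}\big((x-x_0)^2+(z-z_0)^2+10|y|(\rho-|y|)\big).
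\]
Then $\widetilde W\ge w$ on the boundary, $F(\widetilde W)<0$ for $y\ne0$, and $\thk\widetilde W>0$. A positive maximum of $w-\widetilde W$ cannot occur where $y\neq0$. It cannot occur on $y=0$ either, because $w$ would be positive there, and hence smooth. So $w\le\widetilde W$. This gives $w(x_0,0,z_0)=0$, and a comparison of the one sided $y$ derivatives gives the statement about midpoints.

Still in case (b), the two functions $u\chi_{\{\pm u_s>0\}}$ are solutions within $C\kappa_0\rho^2$ of half space solutions, so they are analytic up to their free boundaries with uniform bounds. In case (a), $u-\frac12s^2$ is harmonic and within $C\kappa_0\rho^2$ of an affine function. In both cases we conclude by inverting $y=u_s$.
\end{proof}

\section{Blowups and dimension reduction}

All of our exceptional sets come from the following lemma.

\begin{lemma}[Selection]\label{select}
Let $E\subset\R^3$ be uncountable. To each $\xi\in E$ attach a datum and a curve $r\mapsto\Psi_{\xi,r}$, both in fixed separable metric spaces. Assume that $\Psi_{\xi,r_k}$ has a convergent subsequence whenever $r_k\to0$. Then there are distinct points $\xi_k\to\xi_0$ in $E$ whose data converge to the datum of $\xi_0$, and such that for any $r_k\to0$ a subsequence of $\Psi_{\xi_k,r_k}$ converges to a limit point of $\Psi_{\xi_0,r}$ as $r\to0$.
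\end{lemma}
\begin{proof}
Let $\Omega(\xi)$ be the compact set of limit points. Choose integers $n_j(\xi)$ with $\dist(\Psi_{\xi,r},\Omega(\xi))<1/j$ for $r<1/n_j(\xi)$. The tuples formed by $\xi$, its datum, $\Omega(\xi)$, and $(n_j(\xi))_j\in\N^\N$ are an uncountable subset of a separable metrizable space. One of them is not isolated.
\end{proof}

We call $\xi_k\to\xi_0$ a \emph{selected sequence}. Data from a countable set, with the discrete metric, may be assumed constant along it.

A \emph{sheet solution} at $0\in\Sigma_2$ is the Cauchy--Kovalevskaya solution of $\Delta v=1$ with $v=|\nabla v|=0$ on an analytic surface tangent to $\{Q=0\}$ at the origin. We call the origin \emph{flat} if for each $N$ there is a sheet solution with $u-v=O(r^N)$. The words even and odd refer to reflection in $\{Q=0\}=\{s=0\}$. The next lemma is a variant of results in \cite{FZ}.

\begin{lemma}[The second blowup]\label{second}
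Let $0\in\Sigma_2$ not be flat. There are a sheet solution $v$ and numbers $\lambda>2$, $c>0$ such that $\psi=u-v$ has the following properties. First, $\|\psi\|_r=r^{\lambda+o(1)}$, while the $L^1$ average over $B_r$ of the odd part of $\psi$ is $O(r^{\lambda+c})$. Second, the functions $\psi(r\,\cdot)/\|\psi\|_r$ are precompact in $L^2_{loc}(\R^3)$ as $r\to0$, and their limits are even $\lambda$-homogeneous solutions of the thin obstacle problem on $\{s=0\}$.
\end{lemma}
\begin{proof}
Let $\lambda_*\in(2,\infty)$ be the supremum of the $a$ for which some sheet solution has $u-v=O(r^a)$. Take $0<\epsilon\ll c\ll\min(1,\lambda_*-2)$, and choose $v$ with $M:=\sup_{B_{2r}}|\psi|=O(r^{\lambda_*-\epsilon})$. The function $\psi_-$ is subharmonic, vanishes on the surface $\Gamma=\{v=0\}$, and equals $v$ on $K$. Hence $K\cap B_r$ lies within $CM/r$ of $\Gamma$, and $|K\cap B_r|\le CrM$.

We have $\Delta\psi=-\chi_K$, and $|s|\le C(r^2+M/r)$ on $K\cap B_r$. Test this equation with odd functions which vanish on $\partial B_r$ and have bounded Laplacian. It follows that the odd part of $\psi$ is within $CM(r+M/r^2)=O(r^{\lambda_*+3c})$ of a harmonic function, in $L^1$ average over $B_r$. By Campanato's iteration it equals $h+O(r^{\lambda_*+2c})$, where $h$ is zero or an odd homogeneous harmonic polynomial of degree at least $\max(3,\lambda_*-\epsilon)$. Subtracting $h_s(x,0,z)$ from the height of $\Gamma$ changes $v$ by $h$ plus terms of higher degree. So we may assume $h=0$.

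With $a=\lambda_*+c$, consider the truncated quantities of \cite{FRS},
\[
\mathsf H=r^{-2}\int_{\partial B_r}\psi^2+r^{2a},\qquad \mathsf E=r^{-1}\int_{B_r}|\nabla\psi|^2+ar^{2a}.
\]
On $K$ we have $\psi=-v$ and $\nabla\psi=-\nabla v$, so
\[
r^{-1}\int_{B_r}\big(|\psi|+|\xi\cdot\nabla\psi|\big)|\Delta\psi|\le CM^2(r+M/r^2)\le Cr^c\,\mathsf H .
\]
Green's and Rellich's identities give
\[
r\mathsf H'=2\mathsf E+O(r^c)\mathsf H,\qquad r\mathsf E'=2\int_{\partial B_r}\psi_\nu^2+2a^2r^{2a}+O(r^c)\mathsf H .
\]
By the Cauchy--Schwarz inequality, $r(\mathsf E/\mathsf H)'\ge-Cr^c(1+\mathsf E/\mathsf H)$. So $\mathsf E/\mathsf H$ has a finite limit $\lambda$, and $\mathsf H(Rr)/\mathsf H(r)\to R^{2\lambda}$ for each $R$. By \eqref{kato} and the definition of $\lambda_*$ we have $\lambda_*-\epsilon\le\lambda\le\lambda_*$, so the truncation is negligible.

The normalized functions are therefore bounded in $H^1_{loc}$. A limit $q$ is even, superharmonic, harmonic off the plane, and nonnegative on it, and $q_+$ is subharmonic. Thus $q$ solves the thin obstacle problem. Its Almgren frequency is constantly $\lambda$, so it is homogeneous.
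\end{proof}

Whenever we apply Lemma \ref{select} to a subset of $\Sigma$, the datum will include the stratum, whether the point is flat, and the function $v$ of Lemma \ref{second} on a ball of rational radius. The curve will include $r^{-2}u(\xi+r\,\cdot)$ and $\psi(\xi+r\,\cdot)/\|\psi\|_r$, as elements of $L^2_{loc}$.

\begin{lemma}[Dimension reduction]\label{reduce}
Let $\xi_k\to\xi_0=0$ be a selected sequence in $\Sigma$, let $r_k=|\xi_k|$, and suppose $\xi_k/r_k\to e$. Then $Q(e)=0$. Suppose further that the points are in $\Sigma_2$ and are not flat, and let $v_k,\psi_k$ belong to $\xi_k$. Then along a subsequence $\psi(r_k\cdot)/\|\psi\|_{r_k}$ and $\psi_k(\xi_k+r_k\cdot)/\|\psi\|_{r_k}$ have the same limit $q$, we have $\partial_eq=0$, and $v_k-v=O(\|\psi\|_{r_k})$ on $B_{Rr_k}$ for each $R$.
\end{lemma}
\begin{proof}
Let $u_k$ be the solution belonging to $\xi_k$. Either $u(\xi_k)=0$ or $u_k(0)=0$, and in both cases $Q(e)=0$.

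For the second part, note that $u_k-u=\psi_k-\psi+(v_k-v)$ has a sign. Rescale by $r_k$ and divide by the largest of the norms of the three terms. The functions $v_k-v$ are harmonic and bounded in a fixed ball, so up to a negligible error they are polynomials of bounded degree. They have opposite signs on $\{v_k=0\}$ and $\{v=0\}$. Hence their limit $h$ is a harmonic polynomial vanishing on $\{s=0\}$, and so it is odd. We obtain a function of one sign
\[
aq'(\cdot-e)-bq+h,\qquad a,b\ge0,\quad (a,b,h)\ne0,
\]
where $q,q'$ are normalized blowups at the origin. A nonzero odd function changes sign, so $(a,b)\ne0$. The even part $aq'(\cdot-e)-bq$ has a sign, and so does its leading part at infinity, $aq'-bq$. A signed harmonic function in a half space which is homogeneous of degree greater than one vanishes. Hence $a=b$ and $q=q'$. The same argument applied to $q(\cdot-e)-q$ gives $\partial_eq=0$, since $\lambda-1>1$.
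\end{proof}

\begin{definition}[Axial points]
A point of $\Sigma_1$ is \emph{axial of order} $\lambda=2$, and we put $v=0$, $\psi=u$, $q=Q$. A point as in Lemma \ref{second} is \emph{axial of order} $\lambda$ if some blowup $q$ is invariant along a line. We call the line of invariance the \emph{axis} of $q$.
\end{definition}

By Lemmas \ref{select} and \ref{reduce}, all but countably many points of $\Sigma$ are flat or axial.

\section{Expansions of every order}

Let $(\rho,\theta)$, $|\theta|\le\pi$, be polar coordinates about the axis. By the classification of planar homogeneous solutions of the thin obstacle problem, for $\lambda>2$ the blowup $q$ is a positive multiple of one of the following, to which we attach a \emph{cut} $S$:
\[
\begin{array}{lll}
\rho^\lambda\cos\lambda\theta, & \lambda=4,6,\dots, & S=\emptyset,\\[2pt]
-\rho^\lambda\sin\lambda|\theta|, & \lambda=3,5,\dots, & S=\{\theta=0,\pi\},\\[2pt]
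-\rho^\lambda\sin\lambda|\theta|, & \lambda=\frac72,\frac{11}2,\dots, & S=\{\theta=0\}.
\end{array}
\]
For $\lambda=2$ we put $S=\emptyset$.

A \emph{Jacobi field} is a locally bounded function which, away from the axis, is harmonic off $S$ and vanishes continuously on $S$. By separation of variables it is an orthogonal sum of homogeneous \emph{modes} with degrees in $\frac12\N$. Each mode is a polynomial in $\rho^2$ and the axial variable, times an even or odd homogeneous Jacobi field of two variables. A mode is \emph{low} if this last factor is even and has degree less than $\lambda-1$. (For $\lambda=2$ this means that it is constant.) A field is \emph{tangent} if it has no low modes.

We next define the approximate solutions. Suppose for the moment that
\begin{equation}\label{rate}
u=v+q+O(r^{\lambda+c})
\end{equation}
for some $c>0$ and some $q$ as above. Fix once and for all a countable dense set of orthonormal frames. One of these, $(x,s,z)$, is \emph{suitable} if it is close to a frame in which the $z$ axis is the axis of $q$ and, when $\lambda>2$, the positive $x$ axis is $\theta=0$. The linear map $H(x,s,z)=(x,Q_s,z)$ takes the axis to a line $\{x=\gamma_1z,\ y=0\}$. It turns the Laplacian into the linearization $L_0$ of $F$ at $\hat Q$. Let $w_0=\hat Q$ if $\lambda=2$. Otherwise let $w_0$ be $q\circ H^{-1}$ plus the Taylor terms of $\hat v$ of degree at most $\lambda$. The latter are divisible by $y$.

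We also write $(\rho,\theta)$ for polar coordinates, and $S$ for the cut, in the first two variables of a function $W(x,y,z)$. Let $\zeta=x+\beta y$ be a complex coordinate in which $L_0$, acting on functions $W(x-\gamma_1z,y)$, is a multiple of the Laplacian.

\begin{definition}[Models]
A \emph{model} is the inverse transform of a function $W(x-\gamma(z),y,z)$. Here $\gamma=\gamma_1z+O(z^2)$ is a polynomial, and $W$ is a finite sum of terms $z^k\rho^\nu(\log\rho)^lY(\theta)$, with $\nu\in\frac12\N$ and with $Y$ analytic up to $S$ and zero on $S$. Such a term has \emph{level} $\nu$ and \emph{degree} $k+\nu$. We require the following.
\begin{enumerate}
\item The terms of degree at most $\lambda$ are those of $w_0(x+\gamma_1z,y,z)$.
\item The terms of level less than $\lambda$ are polynomials divisible by $y$.
\item If $\lambda$ is even, $W$ is a polynomial. If $\lambda$ is odd, the terms of level $\lambda$ are polynomials on each side of $S$. Otherwise they are combinations of the real and imaginary parts of $z^ky^b\zeta^{\lambda-b}$, $b=0,1,2,\dots$
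\end{enumerate}
\end{definition}

Near the origin, $W(x,0,z)\asymp|x|^\lambda$ off $S$ and $\thk W\asymp|x|^{\lambda-1}$ on $S$. So a model is nonnegative and $C^{1,1}$, and \eqref{kato} applies to it. The operator $(1-w_{yy})F(w)$ is a polynomial in $D^2w$. Hence the residual is, up to a positive factor, again a finite sum of terms with a level and a degree.

\begin{lemma}[Improving a model]\label{improve}
Let $\mu>\lambda$, and let $v$ be a model.
\begin{enumerate}
\item If the residual is $O(r^{\mu-2})$, it can be made $O(r^N)$, for any $N$, by adding terms of degree at least $\mu$.
\item If the residual is $O(r^\mu)$ and $J$ is a $\mu$-homogeneous tangent field, there is a model $v_J=v+J+O(r^{\mu+1/4})$ with residual $O(r^{\mu-2+1/4})$. On small balls with $|J|\le r^{-1/8}$, the constants are $C(1+|J|)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
We remove the residual one degree at a time. Adding a term of degree $a>\lambda$ changes the residual by $L_0$ of that term, plus terms of degree at least $a-\frac32$. By descending induction on the power of $z$, it is enough to solve the two dimensional equation. A polynomial right hand side has a polynomial solution divisible by $y$. The other terms of the residual have level at least $\lambda-2$. Above that level we solve an ordinary differential equation in $\theta$, raising the power of $\log\rho$ when there is a resonance.

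A product of two nonpolynomial terms has level at least $2\lambda-4>\lambda-2$. So the nonpolynomial terms of level $\lambda-2$ are combinations of second derivatives of terms of level $\lambda$. For odd $\lambda$ we solve by polynomials on each side. For half integer $\lambda$ we use
\[
(\partial_y-\bar\beta\partial_x)(\partial_y-\beta\partial_x)(y^b\zeta^a)=ab(\beta-\bar\beta)y^{b-1}\zeta^{a-1}+b(b-1)y^{b-2}\zeta^a .
\]
Here $a=\lambda-b\ne0$, so there is a solution which uses only $b\ge1$. It vanishes on $S$. This proves the first part.

For the second part, write $J\circ H^{-1}$ in the variables $(x-\gamma_1z,y,z)$. It is a sum of allowed terms and a multiple of $z^{\mu-\lambda+1}\partial_xW_\lambda$, where $W_\lambda$ is the part of $W$ of level and degree $\lambda$. We add the allowed terms to $W$. We produce the last term by changing $\gamma$ by a multiple of $z^{\mu-\lambda+1}$, while keeping the part of level less than $\lambda$ fixed as a polynomial in the original variables. Since $L_0(J\circ H^{-1})=0$, the new residual has no terms of degree $\mu-2$. Each additional factor of $J$ raises the degree by $\mu-\lambda\ge\frac12$, which gives the stated constants.
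\end{proof}

The next lemma is used in two settings.
\begin{itemize}
\item[(I)] The point is axial, $\mu=\lambda$, and $v,\psi$ are as in Section 3. If $\lambda=2$, then $\cC$ is the manifold of quadratic solutions of rank two, and $v_q=q$. If $\lambda>2$, then $\cC$ is the manifold of positive multiples and rotations within $\{Q=0\}$ of the planar solution of degree $\lambda$, and $v_q$ is the inverse transform of $\hat v+q$, taken with the $s$ axis normal to that plane.
\item[(II)] The point satisfies \eqref{rate}, a suitable frame is fixed, and $\mu>\lambda$. The function $v$ is a model with residual $O(r^\mu)$, and $\psi=u-v=O(r^{\mu-2\alpha})$. The set $\cC$ is the space of $\mu$-homogeneous tangent fields, and $v_q$ is given by Lemma \ref{improve}.
\end{itemize}
In both, $0<\alpha<1/100$ is rational, and $[\mu-2\alpha,\mu+\alpha]\setminus\{\mu\}$ does not meet $\frac12\N$. In (I) we also take $\alpha$ smaller than the number $c$ of Lemma \ref{second}. For the $q\in\cC$ which occur below, on balls of radius comparable to $r$, we have $v_q=v+q+O(r^{\mu+2\alpha})$, with residual $O(r^{\mu-2+2\alpha})$.

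\begin{lemma}[Gain of order]\label{gain}
Suppose that one of these settings is given at each point of a set $E$. Then at all but countably many points of $E$ there is $q\in\cC$ with $u-v_q=O(r^{\mu+\alpha/2})$.
\end{lemma}
\begin{proof}
For dyadic $r$ put
\[
d(r)^2=\inf_{q\in\cC}\|\psi-q\|_r^2+r^{2\mu+2\alpha},
\]
and let $q_r\in\overline\cC$ be a minimizer. For other radii we use the nearest dyadic one. Call a sequence $r_k\to0$ \emph{near} if we are in (II), or if $d(r_k)=o(\|\psi\|_{r_k})$.

\emph{Step 1: Compactness.} Along a near sequence, the functions
\[
J_r=(\psi-q_r)(r\,\cdot)/d(r)
\]
subconverge in $L^2_{loc}(B_1)$ to a Jacobi field. Indeed, we may replace $\psi-q_r$ by $u-v_{q_r}$, and then \eqref{kato} gives local bounds. On compact sets away from the axis and from $S$, both $u$ and $v_{q_r}$ are positive, so the limit is harmonic. Near a point of $S$ off the axis, Lemma \ref{persist} shows that both vanish on a common Lipschitz graph. By \eqref{kato}, the limit vanishes continuously there.

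\emph{Step 2: Three annuli.} Let $a\notin\frac12\N\cup\{\mu+\alpha\}$. We claim that for small $r$,
\begin{equation}\label{three}
d(r)\le2^ad(r/2)\quad\Longrightarrow\quad d(r/2)\le2^ad(r/4).
\end{equation}
Suppose this fails along $r_k\to0$. If $d(r_k)\ge c\|\psi\|_{r_k}$ in (I), both ratios tend to $2^\lambda$ by Lemma \ref{second}, which is impossible. So the sequence is near. Let $J$ be the limit from Step 1, and let $\Pi$ be the orthogonal projection onto the tangent space of $\cC$. For dyadic $R<1$, the ratio $d(Rr_k)^2/d(r_k)^2$ tends to
\[
d_\infty(R)^2=\|J-\Pi J\|_R^2+bR^{2\mu+2\alpha}=\sum_\nu c_\nu R^{2\nu},\qquad c_\nu\ge0,
\]
and $d_\infty(1)\le1$. This function is log-convex in $\log R$. The failure of \eqref{three} then forces it to be a positive multiple of $R^{2a}$, a contradiction.

It follows that $\log_2(d(r)/d(r/2))$ has a limit. Since $r^{\mu+\alpha}\le d(r)\le Cr^{\mu-2\alpha}$, the limit lies in $[\mu-2\alpha,\mu+\alpha]$, and the same compactness argument shows that it is $\mu$ or $\mu+\alpha$. If it is $\mu+\alpha$, then $q_r$ converges at a power rate, and \eqref{kato} gives the conclusion. (In (I) the limit of $q_r$ is not zero, because $\|\psi\|_r=r^{\lambda+o(1)}$.)

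If the limit is $\mu$, the functions $J_r$ are precompact in $L^2_{loc}(\R^3)$. Their limits along near sequences are nonzero $\mu$-homogeneous Jacobi fields with $\Pi J=0$. These consist of low modes only. In (II) this is clear. In (I) with $\lambda=2$, the tangent space of $\cC$ consists of all the quadratic tangent fields. In (I) with $\lambda>2$, the field $J$ is even by Lemma \ref{second}, and the only even modes of degree $\lambda$ which are not low are $q$ and $z\partial_xq$. These span the tangent space.

\emph{Step 3: Two points.} Suppose the limit is $\mu$ at uncountably many points. Then $\mu\in\frac12\N$ at those points. Take a selected sequence $\xi_k\to0$ among them. We add $J_r$ to the curve, and we add $\lambda,\mu,\alpha$ to the datum. In (II) we also add the frame, the list of terms of the model, and its coefficients. By Lemma \ref{reduce}, the sequence $r_k=|\xi_k|$ is near, and $\xi_k/r_k$ tends to a unit vector $e$ on the axis.

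Let $G_k$ be the difference of the functions $v_{q_{r_k}}$ belonging to $\xi_k$ and to $0$. Let $n_k$ be the largest of $\|G_k\|_{2r_k}$ and the two values of $d(r_k)$. We show in Step 4 that $G_k(r_k\cdot)/n_k$ subconverges in $L^2_{loc}(\R^3)$ to a tangent field $T$ of polynomial growth. Since the family is ordered, the field
\[
aJ'(\cdot-e)-bJ+T,\qquad a,b\ge0,\quad (a,b,T)\ne0,
\]
has a sign. Here $J,J'$ are nonzero, $\mu$-homogeneous, and made of low modes.

A signed field of polynomial growth has degree at most one, and it is constant if $S=\emptyset$. So its degree is less than $\mu-1$. If it is nonzero it has a low mode, because the lowest even field of two variables is nonnegative. Hence $(a,b)\ne0$. Projection onto the low modes commutes with translation by $e$, so $aJ'(\cdot-e)-bJ$ has degree less than $\mu-1$. Therefore $aJ'=bJ$ and $\partial_eJ=0$. But a low mode which is invariant along the axis has degree less than $\lambda-1<\mu$. This is a contradiction.

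\emph{Step 4: The limit of $G_k$ is tangent.} In (I) with $\lambda=2$, the function $G_k$ is a difference of nearby translates of elements of $\cC$. Its normalized limit is a harmonic polynomial vanishing on the axis.

In (I) with $\lambda>2$, Lemma \ref{reduce} shows that the two tangent planes are within $r_k^{2-o(1)}$ of each other in $B_{Rr_k}$. Up to an error $O(r_k^{\lambda+1/4})$, the function $G_k$ is then the sum of $v_k-v$ and a difference of two nearby horizontal translates of elements of $\cC$. After normalization, the first tends to an odd harmonic polynomial, and the second to a combination of $q$, $\partial_xq$, and $z\partial_xq$. They have opposite parity, so they cannot cancel, and both are tangent.

In (II), rescale the transforms of the two models by $r_k$, and divide them by $r_k^\lambda$. Each has the form $y\pi(x,y,z)+W(x-\gamma(z),y,z)$, where $y\pi$ is a polynomial of level less than $\lambda$, and $W$ has a fixed finite list of terms of level at least $\lambda$. Both functions $W$ tend to $W_\lambda$, and both curves $\gamma$ tend to $\gamma_1z$. In coordinates which straighten one of the curves, the difference is
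\[
y\,\delta\pi+\delta W-\delta\gamma\,(\partial_xW_\lambda+o(1)).
\]
The functions $z^k\rho^\nu(\log\rho)^l$ are linearly independent, and $\partial_xW_\lambda$ has level $\lambda-1$ and is not a polynomial divisible by $y$. So the supremum of the difference on any fixed ball is comparable to $|\delta\pi|+\sup|\delta W|+|\delta\gamma|$. Together with \eqref{kato}, this shows that the normalized differences have uniform polynomial growth. They solve linear elliptic equations with right hand sides tending to zero, and they vanish on $S$ away from the axis. Hence they subconverge to a Jacobi field of the form
\[
T=(\text{a polynomial divisible by }y)+O(\rho^{\lambda-1}).
\]
If $T$ had low modes, the lowest of them would be the leading term of its even part at the axis. This is incompatible with the last formula.
\end{proof}

\begin{theorem}[Expansions of every order]\label{allorders}
At all but countably many axial points, \eqref{rate} holds, and for every suitable frame and every $N$ there is a model $v_N$ with $u-v_N=O(r^N)$ and with residual $O(r^N)$.
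\end{theorem}
\begin{proof}
Lemma \ref{gain} in setting (I) gives \eqref{rate}. For a given frame, let $\mu$ be the supremum of the $a$ for which some model has $u-v=O(r^a)$ and residual $O(r^{a-2})$. The model given by $w_0$ shows that $\mu>\lambda$. If $\mu<\infty$, Lemma \ref{improve} puts us in setting (II), and the conclusion of Lemma \ref{gain} would contradict the definition of $\mu$. So $\mu<\infty$ at only countably many points. There are countably many frames.
\end{proof}

\section{Degenerate points}

\begin{theorem}[Unique continuation at degenerate points]\label{degen}
Let the origin be flat, or a point as in Theorem \ref{allorders} with $\lambda$ even. Then $u$ is analytic near the origin, and $K$ is an analytic surface or, respectively, an analytic curve tangent to the axis.
\end{theorem}

We treat both cases together, and write $\xi=(z,X)$. In the axial case $z\in\R$ and $X=(x,s)$. In the flat case $z\in\R^2$ denotes both tangential variables, $X=s$, and we put $\lambda=2$. For real $c$, let $\cD(c,\rho)$ be the complex disc $|z-c|<\rho$ in the first case, and the bidisc $|\zeta|,|\tilde\zeta|<\rho$ in the second, where $\zeta,\tilde\zeta=(z_1-c_1)\pm i(z_2-c_2)$. For even $k$, let $[h]_k$ be the Taylor coefficient of $(z-c)^k$, respectively of $(\zeta\tilde\zeta)^{k/2}$, in $h$.

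The approximations $v_N$ are analytic. Testing $\Delta u=1-\chi_K$ shows that $|K\cap B_r|=O(r^N)$ for every $N$. Fix one $v_*=v_N$ with $N$ large. For a function $A$ close to $v_*$ in $C^{\lambda+2}$, put $\partial_*=\partial_x-(A_{xs}/A_{ss})\partial_s$. The nondegenerate equations
\[
A_s=0\quad\text{(flat case)},\qquad A_s=\partial_*^{\lambda-1}A=0\quad\text{(axial case)}
\]
define a graph $z\mapsto\Gamma_A(z)$. The \emph{defect} of $A$ is $g_A=(\partial_*^iA\circ\Gamma_A)_{0\le i\le\lambda-2}$. Its first component is $h_A=A\circ\Gamma_A$. On $\Gamma_A$ we have $|\nabla_XA|\le|g_A|$, and at real points
\begin{equation}\label{lower}
A(z,X)\ge c\,|(z,X)-\Gamma_A(z)|^\lambda-C|g_A(z)| .
\end{equation}

A large number $M$ will be fixed at the end. Given $M$, we choose $\eta\ll1/M$. Then we choose the frame and a radius $r_1$ so that the slopes of all the graphs $\Gamma_A$ below are small in terms of $\eta$. Finally we choose $r_0\ll r_2\ll r_1$. Constants and exponents do not depend on $M$ unless they are marked with $\eta$.

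Let $G=\min_su$. For $|z|<r_0$ put $\sigma(z)=G(z)$ in the flat case, and
\[
\sigma(z)=\min_{|x_0|\le r_2}\ \max_{|x|\le2r_2}\big(G(x,z)-C_*|x-x_0|^\lambda\big)\ge0
\]
in the axial case, with $C_*$ fixed and large. Put $\sigma=0$ for $|z|\ge r_0$. We define
\[
K_{c,\rho}=K\cap B_{r_1}\cap\{|z-c|<\rho\},\qquad e(c,\rho)=|K_{c,\rho}|+\sup_{|z-c|<\rho}\sigma,\qquad A_\rho=u-\Pot K_{c,\rho},
\]
where $\Pot E(\xi)=\int_E(4\pi|\xi-\xi'|)^{-1}d\xi'$. Then $\Delta A_\rho=1$ in $B_{r_1}\cap\{|z-c|<\rho\}$, and $|u-A_\rho|\le C|K_{c,\rho}|^{2/3}$.

If $|z'-c|\ge\rho$, the Newtonian kernel with pole at $\xi'=(z',X')$ is holomorphic for
\[
z\in\cD(c,(1-\eta)\rho),\qquad |\operatorname{Im}X|<c_\eta\rho,
\]
because the complex square of $z-z'$ stays away from the negative real axis. Its derivatives of order $j$ are at most $C_\eta|z'-c|^{-1-j}$. Suppose that $|K_{c,\rho'}|\le(\rho')^{N_0}$ for all $\rho'\ge\rho$, with $N_0$ large. Summing over dyadic layers, we find that $A_\rho$ is close in $C^{\lambda+2}$ to $u-\Pot(K\cap B_{r_1})$, and hence to $v_*$, on the part of this complex region where $|X|<r_1/10$. We write $\Gamma_\rho,g_\rho,h_\rho$ for its graph and its defect.

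For real $z$ we then have
\begin{equation}\label{compare}
\sigma\le C\big(|g_\rho|+|K_{c,\rho}|^{2/3}\big),\qquad |g_\rho|\le C\big(\sigma+|K_{c,\rho}|^{2/3}\big)^{1/\lambda}.
\end{equation}
This is clear in the flat case. In the axial case, take $x_0$ on $\Gamma_\rho$ for the first inequality. For the second, a bound $|\min_sA_\rho|\le\epsilon+C_*|x-x_0|^\lambda$ forces the $x$ derivatives of order $i<\lambda$ at $x_0$ to be $O(\epsilon^{1-i/\lambda})$. By the two constants theorem,
\begin{equation}\label{gsmall}
|g_\rho|\le Ce(c,\rho)^\theta\quad\text{on }\cD(c,\rho/2).
\end{equation}
Since $u-v_*=O(r^N)$, we have $K_{0,r}\subset B_{Cr}$. Comparing $A_r$ with each $v_N$ and using \eqref{compare}, we see that $e(0,r)=O(r^N)$ for every $N$.

\begin{lemma}[Propagation of smallness]\label{prop}
There are $c_1,\theta,C,k_0,N_0$, independent of $M$, with the following property. Let $R_1\le c_1R$ and $|c|+R<r_0$, and suppose that
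\begin{equation}\label{hyp}
e(c,\rho)\le\rho^{N_0}\quad\text{for all }\rho\ge R_1 .
\end{equation}
Then for every even $k$ with $k_0\le k\le M|\log e(c,R)|$,
\[
e(c,c_1R)\le R^{-C}\Big(2^{-k}+(R/R_1)^{Ck}e(c,R_1)\Big)^\theta .
\]
\end{lemma}
\begin{proof}
Let $\rho_i=(1+\eta)^iR_1\le R/10$. Consider one layer $E_i=K_{c,\rho'}\setminus K_{c,\rho}$, where $\rho=\rho_i$ and $\rho'=\rho_{i+1}$. Then $A_\rho=A_{\rho'}+\Pot E_i$. Differentiate $h_A$ along the segment between these two functions. The motion of $\Gamma_A$ enters only through $\nabla_XA$, which is small by \eqref{gsmall} for $A_{8\rho}$. Moreover $A-A_{8\rho}$ and $\Gamma_A-\Gamma_{8\rho}$ are at most $C_\eta\rho^{-C}e(c,8\rho)$, and by \eqref{lower} the set $E_i$ lies within $Ce(c,8\rho)^\theta$ of $\Gamma_{8\rho}$. Therefore, on $\cD(c,(1-\eta)\rho)$,
\[
h_\rho(z)-h_{\rho'}(z)=\int_{E_i}\frac{d\xi'}{4\pi|\Gamma_{8\rho}(z)-\Gamma_{8\rho}(z')|}+O\big(C_\eta\rho^{-C}e(c,8\rho)^\theta|E_i|\big),
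\]
where the distance is continued analytically. By Lemma \ref{kernel} of the appendix and Cauchy's estimate,
\[
[h_\rho-h_{\rho'}]_k\ge\frac{|E_i|}{(\rho')^{k}}\Big(\frac1{8\pi k\rho'}-C_\eta\rho^{-C}(1+3\eta)^ke(c,8\rho)^\theta\Big)\ge\frac{|E_i|}{k(\rho')^k}.
\]
In the last step we used $e(c,8\rho)^2\le(8\rho)^{N_0}e(c,R)$, the upper bound on $k$, and $\eta M\ll\theta$.

All of these increments are positive. Summing them and using \eqref{gsmall} at the radius $R_1$, we get
\begin{equation}\label{moment}
\sum_i|E_i|\rho_i^{-k}\le C^k\Xi,\qquad \Xi=R^{-k}+R_1^{-k}e(c,R_1)^\theta .
\end{equation}
Now let $\rho$ be the first radius $\rho_i\ge4c_1R$. Then $|K_{c,\rho}|\le(C\rho)^k\Xi$. We also have $|g_{\rho_i}-g_{\rho_{i+1}}|\le C_\eta\rho_i^{-C}|E_i|$ on $\cD(c,\rho_i/2)$. We estimate the Taylor coefficients of $g_\rho$ of degree at most $k/2$ by summing these differences from $R_1$ to $\rho$ and using \eqref{moment}. For the other coefficients we use that $g_\rho$ is bounded. This gives
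\[
|g_\rho|\le C_\eta\rho^{-C}(C\rho)^k\Xi+C2^{-k/3}\quad\text{on }\cD(c,\rho/4).
\]
Choose $c_1$ so that $C\rho\le R/2$, and apply \eqref{compare}. The factor $C_\eta$ is absorbed in $R^{-C}$, since $R<r_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{degen}]
It is enough to show that $e(0,r)=0$ for some $r>0$. Then $u=A_r$ is analytic, its defect vanishes, and $K=\Gamma_r$ by \eqref{lower}. Suppose instead that $\phi(r)=-\log e(0,r)$ is finite for all $r>0$.

Apply Lemma \ref{prop} with $c=0$ and the largest allowed $k$, and let $R_1\to0$. Since $e(0,\cdot)$ vanishes to infinite order, we get $\phi(c_1R)\ge\frac14\theta M\phi(R)$ for small $R$. Hence
\begin{equation}\label{fast}
\phi(r)\ge r^{-a(M)}\ \text{ for small }r,\qquad a(M)\to\infty\ \text{ as }M\to\infty .
\end{equation}
We will prove an upper bound with an exponent independent of $M$.

By \eqref{fast}, the monotone function $1/\phi$ is at most $r^2$. The weak type inequality for the maximal function of its derivative gives arbitrarily small $b$ such that
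\[
|1/\phi(r)-1/\phi(b)|\le|r-b|/2\qquad\text{for }0<r<2b .
\]
Put $\ell=6/c_1$, $b_{-1}=b$, $b_0=b-1/\phi(b)$, and
\[
b_{i+1}=b_i-h_i,\qquad h_i=\min(b-b_i,b_i)/\ell .
\]
We claim that $\phi(b_{i+1})\le M_0\phi(b_i)$ for all $i\ge-1$, with $M_0\ge2$ independent of $M$. For $i=-1$ this follows from the choice of $b$.

Assume the claim before the index $i\ge0$. We apply Lemma \ref{prop} with $|c|=b_i-2h_i$, $R_1=h_i$, and $R=\ell h_i/2$. For $\rho\ge b_i/\ell$, condition \eqref{hyp} follows from the infinite order vanishing, once $r_1$ and $r_0$ are small. For $h_i\le\rho<b_i/\ell$ we have $\rho\ge1/(\ell\phi(b))$, so $\phi(b+\rho)\ge1/((\ell+1)\rho)$, and \eqref{hyp} holds again. The interval $[b_i,b_i+R]$ meets at most $\ell+2$ of the earlier steps, so
\[
\phi(b_i)\le M_0^{\ell+2}|\log e(c,R)| .
\]
If $M\ge20M_0^{\ell+2}/\theta$, we may take for $k$ the even integer nearest to $10\phi(b_i)/\theta$.

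Suppose $\phi(b_{i+1})>M_0\phi(b_i)$. The inner ball lies in $\{|z|<b_{i+1}\}$, so $(R/R_1)^{Ck}e(c,R_1)\le2^{-k}$, provided $M_0$ is large in terms of $\ell,C,\theta$. Thus $e(c,3h_i)\le h_i^{-C}e^{-6\phi(b_i)}$. At most $C/h_i$ such balls cover $\{b_{i+1}\le|z|<b_i\}$, and $\phi(b_i)\ge1/(\ell h_i)$. We obtain $e(0,b_i)\le2e^{-2\phi(b_i)}$, which is absurd. This proves the claim.

Eventually $b_{i+1}=(1-1/\ell)b_i$. So the claim gives $\phi(r)=O(r^{-a_0})$, with $a_0$ independent of $M$. For large $M$ this contradicts \eqref{fast}.
\end{proof}

\section{The linear problem along an edge}

In this section and the next, the origin is a point as in Theorem \ref{allorders} with $S\ne\emptyset$. We replace $w$ by $R^{-2}w(R\,\cdot)$ for a small fixed $R$. By Lemma \ref{persist}, in the region $|z|<c\rho$, $\rho<3$, the function $w$ vanishes on $S$, is analytic up to $S$, and extends holomorphically to distance $c\rho$.

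Fix a planar open set $\omega$ with $B_1\setminus S\subset\omega\subset B_2\setminus S$, whose boundary is smooth away from the origin when the two sides of $S$ are counted separately. Fix a radial cutoff $\chi$ supported in $B_{1/2}$ and equal to one on $B_{1/4}$. Let $\nu_0=1$ if $\lambda$ is odd, and $\nu_0=\frac12$ otherwise. Put $\nu_i=\nu_0+i$, define $m\ge2$ by $\nu_m=\lambda$, and let $e_\nu=\rho^\nu\sin\nu|\theta|$. For $i<m$ let $E_i$ be the span of $\chi e_{\nu_i}$. Let $E_m$ be spanned by the restrictions of $\chi e_\lambda\log\rho$ to the components of $\omega$.

Let $C^k_\beta$ be the space of functions on $\omega$ whose scale invariant $C^{k,\alpha}$ norm on the dyadic annulus of radius $\rho$ is $O(\rho^\beta)$. Let $P_a$ denote the polynomials in $(x,y)$ of degree less than $a$. For $0\le i\le m$ put $\beta_i=\nu_i-\frac14$, and define
\begin{align*}
\cX_i&=\chi yP_{\beta_i-1}+C^{k+2}_{\beta_i}, & \cY_i&=P_{\beta_i-2}+C^k_{\beta_i-2},\\
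\cX=\cX_{m+1}&=\chi yP_{\lambda-1}+\{\chi\rho^\lambda Y(\theta)\}+C^{k+2}_{\lambda+\alpha}, & \cY=\cY_{m+1}&=P_{\lambda-2}+\{\rho^{\lambda-2}Y(\theta)\}+C^k_{\lambda-2+\alpha}.
\end{align*}
The angular functions are of class $C^{k+2,\alpha}$ and $C^{k,\alpha}$ respectively, and elements of the spaces $\cX_i$ vanish on $\partial\omega$. Unless we say otherwise, $k=1$ and $\alpha=\frac14$. We will also use $k=0$, and everything below holds with $\alpha=\frac18$ as well. The spaces decrease with $i$. Since $\lambda\ge3$, the space $\cY$ is an algebra of Lipschitz functions on $\omega$, and it multiplies each $\cY_i$ into itself. Note that $\Delta E_i\subset\cY$.

\begin{lemma}[The cross section]\label{cross}
For $0\le i\le m+1$, the planar Laplacian is an isomorphism from $\cX_i\oplus E_0\oplus\dots\oplus E_{i-1}$ onto $\cY_i$.
\end{lemma}
\begin{proof}
A polynomial has a particular solution divisible by $y$. A term $\rho^{\lambda-2}Y$ has one of the form $\rho^\lambda\tilde Y$ plus an element of $E_m$, near the origin. For the remaining part we use Kondrat'ev's theorem in weighted H\"older spaces \cite{Ko,MP}: if $\beta>0$ is not an exponent of the corner, the solution of the Dirichlet problem with right hand side in $C^k_{\beta-2}$ is an element of $C^{k+2}_\beta$ plus a combination of homogeneous solutions of degree less than $\beta$. The odd homogeneous solutions are polynomials divisible by $y$, and the even ones are the $e_{\nu_j}$. Injectivity is the maximum principle.
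\end{proof}

We will let $z$ range over the lens $\DD_r=r\DD$, where
\[
\DD=\{|z-i\kappa|<\sqrt{1+\kappa^2}\}\cap\{|z+i\kappa|<\sqrt{1+\kappa^2}\}
\]
and $\kappa>0$ is small. Its vertices are $\pm r$, and it is close to a disc. Holomorphic functions of $z$ carry the supremum norm.

Let $\Phi_\gamma(x,y,z)=(x+\gamma(z)\chi(x,y),y,z)$. Under $\Phi_\gamma$ the coordinate derivatives become
\[
\sD_x=(1+\gamma\chi_x)^{-1}\partial_x,\qquad \sD_y=\partial_y-\gamma\chi_y\sD_x,\qquad \sD_z=\partial_z-\gamma'\chi\sD_x .
\]
Let $F(W,\gamma)$ be the operator $F$ written with these derivatives. It makes sense for complex $\gamma$. Let $\Psi=(1-\chi(\cdot/2))w$, which carries the boundary values of $w$.

\begin{definition}[States]\label{state}
A \emph{state} on $\DD_r$ is a bounded holomorphic function $Z=(W,\gamma,g)$ of $z\in\DD_r$, real for real $z$, with $W-\Psi\in\cX$, $\gamma\in\mathbb C$, and $g=(g_i)_{i\ne m-1}$, $g_i\in E_i$. We require that $W-\Psi$, $\gamma$, and their first two $z$ derivatives have norm less than $\kappa_1$, and that for $0<|x|\le1$,
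\begin{equation}\label{sign}
\operatorname{Re}W(x,0,z)>a|x|^\lambda\ \text{ off }S,\qquad \operatorname{Re}\thk W>a|x|^{\lambda-1}\ \text{ on }S .
\end{equation}
We call $g$ the \emph{defect}. The number $\kappa_1$ is small in terms of $\kappa$, and $a>0$ is fixed. The frame and $R$ are chosen so that $\Psi$ and its derivatives are just as small.
\end{definition}

The linearization of $F(W,\gamma)$ in $W$ has the form
\[
L=L^\perp+L',\qquad L'=\partial_z^2+(a_1\partial_x+a_2\partial_y)\partial_z .
\]
Here $L^\perp$ involves only $\partial_x,\partial_y$, and has no term of order zero. The coefficients $a_1,a_2$ and those of $L^\perp-\Delta$ are small in $\cY$. So Lemma \ref{cross} remains true, for each $z$, when $\Delta$ is replaced by $L^\perp$ on the summand $\cX_i$. Let $R_i:\cY_i\to\cX_i$ be the first component of the inverse. Then $L^\perp R_if-f\in\cY$.

Given $0<h<\frac12$, we write $\Lambda$ for any quantity of the form $C(hr)^{-C}$. An estimate containing $\Lambda$ is understood to hold on $\DD_{(1-h)r}$. By subdividing $h$ we can compose finitely many such estimates. By Cauchy's estimate, $L'$ maps holomorphic $\cX_i$-valued functions to $\cY_{i+1}$-valued ones, with norm $\Lambda$. It loses only one derivative in $(x,y)$, so it even takes the spaces with $k=0$ to those with $k=1$. For $i\le m$ define
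\[
\cP_i=R_i-R_{i+1}L'R_i+\dots\pm R_mL'\cdots L'R_i,\qquad \cS[g]=\sum_{i\ne m-1}\cP_i\Delta g_i .
\]
For $f\in\cY_i$, even with $k=0$, we have $\cP_if\in\cX_i$, and $L\cP_if-f\in\cY$ with $k=1$. In particular $L\cS[g]\in\cY$. The two \emph{errors} of a state are
\begin{align*}
\FF(Z)&=F(W,\gamma)+L\cS[g], &&\text{measured in }\cY\text{ on }\DD_r,\\
\EE(Z)&=w\circ\Phi_\gamma-W-\cS[g], &&\text{measured in }L^\infty(\omega\times(-r,r)).
\end{align*}

\begin{lemma}[Linearization]\label{linear}
There is $N_*$ with the following property. Let $Z$ be a state with $\|\FF(Z)\|+|g|\le2\eta\le(hr)^{N_*}$. There is a linear bijection $\delta Z\mapsto J$ from holomorphic increments onto the holomorphic functions with values in $\cX_0$ (with $k=0$) for which $LJ$ is holomorphic with values in $\cY$. It satisfies $|\delta Z|\le\Lambda(\|J\|+\|LJ\|)$. If $|\delta Z|\le(hr)^{N_*}$, then
\begin{align}
\FF(Z+\delta Z)&=\FF(Z)+LJ+O\big(\Lambda(\eta+|\delta Z|)|\delta Z|\big),\label{linF}\\
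\EE(Z+\delta Z)\circ\tau&=\EE(Z)-J+O\big(\Lambda(\eta+|\delta Z|)|\delta Z|^{1/4}\big),\label{linE}
\end{align}
where $\tau=\Phi_{\gamma+\delta\gamma}^{-1}\circ\Phi_\gamma$.
\end{lemma}
\begin{proof}
Write $F=F(W,\gamma)$, so that $\|F\|\le\Lambda\eta$. Varying $\gamma$ while $W\circ\Phi_\gamma^{-1}$ is held fixed gives the identity
\[
L(\delta\gamma\,\chi\sD_xW)+\partial_\gamma F[\delta\gamma]=\delta\gamma\,\chi\sD_xF .
\]
Here $\chi\sD_xW\in\cX_{m-1}$ and $\chi\sD_xF\in\cY_{m-1}$, with $k=0$. We put
\[
T[\delta\gamma]=\delta\gamma\,\chi\sD_xW-\cP_{m-1}(\delta\gamma\,\chi\sD_xF),\qquad J=\delta W+\cS[\delta g]-T[\delta\gamma].
\]
Then $LT[\delta\gamma]=-\partial_\gamma F[\delta\gamma]+O(\Lambda\eta|\delta\gamma|)$ in $\cY$. The maps $F$, $\cS$, and $L\cS$ depend holomorphically on $Z$, and the last two are linear in $g$. So Taylor's formula gives \eqref{linF}. Next, $W\circ\tau=W-\delta\gamma\,\chi\sD_xW+O(\delta\gamma^2)$, and elements of $\cX_0$ are H\"older continuous with exponent $\frac14$. This gives \eqref{linE}.

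It remains to invert the map. Suppose $J_i\in\cX_i$ and $L^\perp J_i\in\cY_{i+1}$. Comparing the isomorphisms with indices $i$ and $i+1$, we find a unique $\pi_iJ_i\in E_i$ such that
\[
J_i-R_i\Delta(\pi_iJ_i)\in\cX_{i+1}.
\]
This is computed separately for each $z$. It applies whenever $J_i\in\cX_i$ and $LJ_i\in\cY$. Starting from $J_0=J$, for $i\neq m-1$ we must therefore take $\delta g_i=\pi_iJ_i$, and we continue with $J_{i+1}=J_i-\cP_i\Delta\delta g_i$.

At the index $m-1$ we use $T$ instead. Modulo $\cX_m$ we have $T[\delta\gamma]=\delta\gamma\,\varphi$, where $\varphi=\chi\sD_xW-R_{m-1}(\chi\sD_xF)$. So we need a lower bound for $b=\pi_{m-1}\varphi$. The function $\chi\sD_xW$ is the sum of an element of $\cX_m$ of norm $\Lambda$ and an element of $\cX_{m-1}$ of norm $\Lambda(|b|+\eta)$. Taking thicknesses at a small $x>0$ and using \eqref{sign}, we get
\[
ax^{\lambda-2}\le\Lambda(|b|+\eta)x^{\lambda-9/4}+\Lambda x^{\lambda-2+\alpha}.
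\]
Choosing $x$ to be a power of $1/\Lambda$ gives $|b|\ge1/\Lambda$, if $N_*$ is large. This determines $\delta\gamma$.

We end with $\delta W=J_{m+1}\in\cX$, at first with $k=0$. Since $L^\perp\delta W=L\delta W-L'\delta W$ lies in $\cY$ with $k=1$, we have $\delta W\in\cX$ with $k=1$.
\end{proof}

The next proof combines Angenent's parameter trick \cite{A} with complex scaling. The shape of the lens matters: ellipticity survives along any contour of finite slope.

\begin{lemma}[Holomorphic extension]\label{extend}
Let $f$ be holomorphic on $\DD_r$ with values in $\cY$. Let $J$ be a bounded weak solution of $LJ=f$ in $\omega\times(-r,r)$ which vanishes on $\partial\omega\times(-r,r)$. Then $J$ extends holomorphically in $z$, and $\|J\|_{\cX_0}\le\Lambda(\sup|J|+\|f\|)$, where the supremum is over real points.
\end{lemma}
\begin{proof}
Normalize so that $\sup|J|+\|f\|=1$. Write a slightly smaller lens as $\{t+i\varsigma\psi(t):t\in I,\ |\varsigma|<1\}$. Then $\psi$ vanishes at the ends of $I$, and $|\psi'|\le1/\kappa$. By Caccioppoli's inequality, $\|J\|_{H^1(\omega\times I)}\le\Lambda$.

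For complex $\mu$ near the segment $[-i,i]$, substitute $z=t+\mu\psi(t)$ in the equation, and multiply it by $c=1+\mu\psi'$. The operator becomes a small perturbation of $c\Delta_{x,y}+\partial_tc^{-1}\partial_t$. For $\mu=i\varsigma$ we have $\operatorname{Re}c=1$ and $\operatorname{Re}c^{-1}\ge\kappa^2/2$. So the operator is coercive on $H^1_0(\omega\times I)$ when $\kappa_1$ is small. Let $J_\mu$ be the solution with the boundary values of $J$. It is holomorphic in $\mu$, and its $H^1$ norm is at most $\Lambda$.

For small real $\mu$, uniqueness gives $J_\mu(\cdot,t)=J(\cdot,t+\mu\psi(t))$. Hence $\partial_\mu J_\mu=\psi c^{-1}\partial_tJ_\mu$ for these $\mu$, and therefore for all $\mu$. This is the Cauchy--Riemann equation for the function $t+i\varsigma\psi(t)\mapsto J_{i\varsigma}(\cdot,t)$. By the mean value property, $J$ extends holomorphically with values in $H^1_0(\omega)$ and with norm $\Lambda$. The equation persists by analytic continuation.

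Since $J$ vanishes on $S$, its scale invariant $H^1$ norms on dyadic annuli are bounded. Repeated use of Cauchy's estimate and of planar elliptic estimates for $L^\perp J=f-L'J$ gives $J\in C^2_0$. Then $f-L'J\in\cY_0$, and $J=R_0(f-L'J)$ by uniqueness in $H_0^1(\omega)$.
\end{proof}

\section{Double points and cusps}

\begin{lemma}[Approximate states]\label{approx}
If the frame and $R$ are chosen properly, there is $a>0$ with the following property. For every $N$ and all $r<r(N)$, there is a state on $\DD_r$ with zero defect and with errors at most $r^N$. It satisfies Definition \ref{state} with $\kappa_1/2$ and $2a$ in place of $\kappa_1$ and $a$.
\end{lemma}
\begin{proof}
Let $w_n=W_n(x-\gamma_n(z),y,z)$ be the transform of the model $v_n$. By Lemma \ref{persist} and the two constants theorem, $w-w_n=O(\rho^{\theta n})$ on complex $c\rho$-neighborhoods of the real points with $|z|<c\rho$. With $\chi_r=\chi(\cdot/\sqrt r)$, we take
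\[
\gamma=\gamma_n,\qquad W=\chi_rW_n+(1-\chi_r)\,w\circ\Phi_\gamma,\qquad g=0 .
\]
Both errors are supported in $\rho\le\sqrt r$ and are $O(r^{cn-C})$. So it suffices to take $n$ large.

To check Definition \ref{state}, fix one large $n_1\le n$. Since $w_n-w_{n_1}=O(r^{n_1})$, the thicknesses differ by $O(r^{n_1/2})$. Hence $\gamma_n-\gamma_{n_1}$ and $W_n-W_{n_1}$ only have terms of degree at least $n_1/(2\lambda)$. It follows that $W-w_{n_1}\circ\Phi_{\gamma_{n_1}}$ and its first two $z$ derivatives have norm $O(R^\lambda)+o(1)$ as $r\to0$. The rescaled model $w_{n_1}$ is small when the frame is close to the adapted one and $R$ is small. It satisfies \eqref{sign} with a constant comparable to $R^{\lambda-2}$.
\end{proof}

\begin{lemma}[The Newton step]\label{newton}
There is $c_2>0$, depending only on $\lambda$, with the following property. Let $Z$ be a state on $\DD_r$ with errors at most $\epsilon$ and defect at most $\eta$, where $\epsilon\le\eta\le(hr)^N$ and $N$ is large. Then there is $\delta Z$ on $\DD_{(1-h)r}$ with $|\delta Z|\le\Lambda\epsilon$, such that the errors of $Z+\delta Z$ are at most $\Lambda\eta^{1+c_2}$.
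\end{lemma}
\begin{proof}
At real points we have $|w\circ\Phi_\gamma-W|+|F(W,\gamma)|\le\Lambda\eta$. Put $\rho_0=\eta^{1/(4\lambda)}$. By \eqref{sign}, Lemma \ref{persist} applies in the region $\rho\ge\rho_0/4$. So $w\circ\Phi_\gamma$ vanishes on $S$ there and is smooth up to it. Schauder estimates for the difference of two solutions give $|D^2(w\circ\Phi_\gamma-W)|\le\Lambda\eta\rho_0^{-2}$ for $\rho\ge\rho_0$. In that region, therefore,
\[
L\EE=-\FF+O(\Lambda\eta^2\rho_0^{-4}),\qquad \EE=0\ \text{ on }\partial\omega .
\]
On a slightly shorter real cylinder, solve $LJ=-\FF$ with $J=0$ on the lateral boundary. On the two ends prescribe $\EE$, cut off inside $\rho\le\rho_0$. The maximum principle gives $|J|\le C\epsilon$. By Lemmas \ref{extend} and \ref{linear}, $J$ corresponds to an increment with $|\delta Z|\le\Lambda\epsilon$. In view of \eqref{linF} and \eqref{linE}, it remains to prove that $|\EE-J|\le\Lambda\eta^{1+c_2}$.

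For $\theta\in[0,2\pi]$, the function $\rho^{-1/4}\cos\frac3{10}(\theta-\pi)$ is a positive strict supersolution for $\Delta$, and hence for $L$. The maximum principle in $\{\rho>\rho_0\}$ gives
\[
|\EE-J|\le C\epsilon(\rho_0/\rho)^{1/4}+\Lambda\eta^2\rho_0^{-4}.
\]
This is enough where $\rho\ge\sqrt{\rho_0}$.

Where $\rho\le\sqrt{\rho_0}$, we have $|J|+|\cS[g]|\le\Lambda\eta\rho_0^{1/8}$, since both functions lie in $\cX_0$. Let $v$ be the inverse transform of $W\circ\Phi_\gamma^{-1}$. The function $|u-v|$ is at most $\Lambda\eta$, and its Laplacian is at least $-\Lambda\eta$. By Lemma \ref{persist} it vanishes on a Lipschitz graph over $\{x-\gamma\ge\rho_0\}$. So on balls centered on the edge of $v$, its supremum drops by a fixed factor at each dyadic scale from $chr$ down to $C\sqrt{\rho_0}$, up to the contribution of the right hand side. This gives $|w\circ\Phi_\gamma-W|\le\Lambda\eta\rho_0^c$ for $\rho\le\sqrt{\rho_0}$, with a universal $c>0$.
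\end{proof}

\begin{lemma}[Stability of the defect]\label{stable}
Let $Z$ and $Z^*$ be states on $\DD_r$ with errors at most $\epsilon\le r^N$, where $N$ is large. If $|g|\le\sqrt\epsilon$ and $g^*=0$, then $|g|\le Cr^{-C}\epsilon$ on $\DD_{r/4}$.
\end{lemma}
\begin{proof}
Here $h$ is a fixed small number. At real points, $W\circ\Phi_\gamma^{-1}$ and $W^*\circ\Phi_{\gamma^*}^{-1}$ are both within $\Lambda\sqrt\epsilon$ of $w$. Their one sided second derivatives are bounded, so their thicknesses differ by at most $\Lambda\epsilon^{1/4}$. Evaluating at $x=\max(\gamma,\gamma^*)$ and using \eqref{sign}, we get $|\gamma-\gamma^*|^{\lambda-1}\le\Lambda\epsilon^{1/4}$. Hence $W-W^*$ is uniformly bounded by a power of $\epsilon$. It is also bounded in $\cX$ with $\alpha=\frac14$. By interpolation and the two constants theorem, $\delta Z=Z-Z^*$ is at most $\epsilon^\theta$ on $\DD_{r/2}$, in the norms with $\alpha=\frac18$.

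Apply Lemma \ref{linear} at $Z^*$ in these norms. The function $J$ belonging to $\delta Z$ satisfies $\|LJ\|+\sup|J|\le\Lambda(\epsilon+|\delta Z|^{5/4})$. By Lemmas \ref{extend} and \ref{linear}, the same bound holds for $|\delta Z|$ on a slightly smaller lens. A fixed number of repetitions gives $|\delta Z|\le\Lambda\epsilon$ on $\DD_{r/4}$.
\end{proof}

\begin{theorem}[Unique continuation at double points and cusps]\label{edge}
Let the origin be a point as in Theorem \ref{allorders} with $S\ne\emptyset$. Then it is an analytic double point if $\lambda$ is odd, and an analytic cusp point otherwise. The singular curve is tangent to the axis.
\end{theorem}
\begin{proof}
We choose $\delta\ll c_2$, then $\kappa\ll\delta$, then $\kappa_1$, the frame, and $R$. Next we take $N_0$ large, and finally $r_0$ small. Put
\[
\epsilon_0=r_0^{N_0},\qquad \epsilon_{j+1}=\epsilon_j^{1+\delta},\qquad \eta_j=\epsilon_j^{1-10\delta},\qquad h_j=\epsilon_j^{1/N_0}.
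\]

\emph{Step 1: The iteration.} We construct radii $r_j\ge\epsilon_j^{1/N_0}$ and states $Z_j$ on $\DD_{r_j}$, with errors at most $\epsilon_j$ and with defects $g_j$ of size at most $\eta_j$. (In this proof the subscript of $g$ numbers the step.) Lemma \ref{approx} provides $Z_0$.

At step $j$ we have $\Lambda\le\epsilon_j^{-\delta}$, by the choice of $N_0$. Lemma \ref{newton} gives $Z_{j+1}$ on $\DD_{(1-h_j)r_j}$, with errors at most $\epsilon_{j+1}$ and with
\begin{equation}\label{step}
|Z_{j+1}-Z_j|\le\epsilon_j^{1-\delta}\ll\eta_{j+2}.
\end{equation}
The same bound holds for two $z$ derivatives. These corrections have a small sum, so the conditions of Definition \ref{state} are preserved. Let $r_{j+1}$ be the largest $r\le(1-h_j)r_j$ such that $|g_{j+1}|\le\eta_{j+1}$ on $\DD_r$.

Apply Lemma \ref{stable} to $Z_{j+1}$ and the state of Lemma \ref{approx}, at the radius $4\epsilon_{j+1}^{1/N_0}<r_j/2$. This shows that $r_{j+1}$ exists, and that $r_{j+1}\ge\epsilon_{j+1}^{1/N_0}$. So the iteration continues.

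\emph{Step 2: The defect never forces the lens to shrink.} Call $j\ge1$ \emph{active} if $r_j<(1-h_{j-1})r_{j-1}$. In that case the supremum of $|g_j|$ on $\DD_{r_j}$ is exactly $\eta_j$. By \eqref{step}, the single holomorphic function $g_{j-1}$ then satisfies
\[
\sup_{\DD_{r_{j-1}}}|g_{j-1}|\le\eta_{j-1},\qquad \sup_{\DD_{r_j}}|g_{j-1}|\ge\tfrac12\eta_j,\qquad \sup_{\DD_{r_{j+1}}}|g_{j-1}|\le2\eta_{j+1}.
\]
The function $\log|g_{j-1}|$ is subharmonic, and $\log\eta_j=(1+\delta)^j\log\eta_0$. So at some point of $\partial\DD_{r_j}$, the harmonic measure of $\partial\DD_{r_{j+1}}$ in $\DD_{r_{j-1}}\setminus\overline{\DD}_{r_{j+1}}$ is at most $1/(2+\delta)+C/(\delta|\log\eta_j|)$. Put $d_j=\log(r_j/r_{j+1})$. Lemma \ref{lens} of the appendix now gives
\begin{equation}\label{growth}
\frac{d_j}{d_{j-1}}\ge1+\delta-\frac{C\kappa}{1+d_j}-\frac C{\delta|\log\eta_j|}\ge1+\frac\delta2 .
\end{equation}
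Since $h_j<h_{j-1}$, it follows that $j+1$ is active too.

So if one index is active, all later ones are, and $d_j$ grows geometrically. The two error terms in \eqref{growth} are then summable, and $d_j\ge c(1+\delta)^j$. Hence $r_{j+1}/r_j\to0$, and $\epsilon_{j+1}\ge r_{j+1}^N$ for some fixed $N$. For large $j$, Lemma \ref{approx} therefore gives a state on $\DD_{8r_{j+1}}$ with zero defect and with errors at most $\epsilon_{j+1}$. By Lemma \ref{stable}, $|g_{j+1}|\le\eta_{j+1}$ on $\DD_{2r_{j+1}}$. This contradicts the definition of $r_{j+1}$. Thus no index is active.

\emph{Step 3: The limit.} We now have $r_j\to r_\infty>0$. On $\DD_{r_\infty}$ the states converge, and their defects and errors tend to zero. So $w\circ\Phi_\gamma=W$ at real points, where $W$ and $\gamma$ are holomorphic in $z$ and satisfy \eqref{sign}. Thus $K$ consists of the segments between $f_\pm=-w_y(x,0^\pm,z)$ over the points with $x-\gamma(z)\in S$, and $f_+-f_-\asymp|x-\gamma|^{\lambda-1}$. The density of $K$ at a free boundary point is zero exactly on the analytic curve
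\[
z\mapsto(\gamma(z),\,-W_y(0,0,z),\,z).
\]
Comparing thicknesses with a model gives $\gamma'(0)=\gamma_1$, so this curve is tangent to the axis. When $\lambda$ is odd, the two functions $u\chi_{\{\pm u_s>0\}}$ are solutions with regular free boundaries, so $f_\pm$ are analytic.
\end{proof}

\section{Counting the singular times}

\begin{proof}[Proof of Theorem \ref{main}]
By Section 3 and Theorem \ref{allorders}, there is a countable set $\Sigma_*$ such that Theorem \ref{degen} or Theorem \ref{edge} applies at each point of $\Sigma\setminus\Sigma_*$. The analytic points are relatively open in each $\Sigma(t)$. This proves the first part.

Suppose there are uncountably many singular times. By Lemma \ref{onetime}, there are uncountably many $t$ for which $\Sigma(t)$ is nonempty and does not meet $\Sigma_*$. Near any of its points, such a $\Sigma(t)$ is a curve or a surface.

If uncountably many of these sets contain a surface, then one rational line crosses uncountably many of the surfaces transversally. The crossing points are distinct, by Lemma \ref{onetime}. A selected sequence among them has its limit direction $e$ along the line. But Lemma \ref{reduce} gives $Q(e)=0$, so $e$ is tangent to the surface. This is a contradiction.

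Otherwise one rational plane crosses uncountably many of the curves transversally. The crossing points are axial. At each of them the normalized blowup is unique by \eqref{rate}, and its axis is tangent to the curve. A selected sequence has its limit direction in the plane, while Lemma \ref{reduce} puts that direction on the axis. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $t<t'$, the function $(t/t')u^{t'}$ is a supersolution of \eqref{HS} at time $t$. Hence $u^{t'}\ge(t'/t)u^t$, and the family is ordered in $U=\R^3\setminus(\overline D\cup\operatorname{supp}u_I)$. So Theorem \ref{main} applies. If $u_I=0$, the free boundary stays in a compact subset of $U$ while $t$ stays in a compact subset of $(0,\infty)$. Regular points persist under uniformly small perturbations, and $u^t$ is continuous in $t$. So the regular times form an open set.
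\end{proof}

\section{Appendix}

Here we prove the two facts from complex analysis which were used in Sections 5 and 7.

\begin{lemma}[Positivity of the coefficients]\label{kernel}
Let $z$ have one or two components, and let $\Gamma(z)=(z,f(z))\in\mathbb C^3$. Suppose that $f$ is holomorphic on $\cD(0,3)$, is real at real points, and has $|\nabla f|\le\epsilon$. If $\epsilon$ is small, $z'$ is real with $|z'|=1$, and $k$ is even and large, then
\[
\big[\,|\Gamma(\cdot)-\Gamma(z')|^{-1}\big]_k\ge\frac1{2k}.
\]
\end{lemma}
\begin{proof}
In one variable we may take $z'=1$. The kernel is $U(z)/(1-z)$, where $U=1+O(\epsilon^2)$ is holomorphic for $|z|<3$. So the coefficient is $U(1)+O(2^{-k})$.

In two variables, rotate so that $z'$ has $\zeta=\tilde\zeta=1$. Put $p=1-\zeta$ and $\tilde p=1-\tilde\zeta$. Write $f-f(z')=ap+b\tilde p$, with $a,b$ holomorphic and $O(\epsilon)$. The square of the distance factors as
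\[
p\tilde p+(ap+b\tilde p)^2=P\tilde P,\qquad P=cp+\frac{b^2}c\,\tilde p,\qquad \tilde P=c\tilde p+\frac{a^2}c\,p,
\]
where $c$ is the root near $1$ of $c^2+a^2b^2c^{-2}=1+2ab$. The map $(p,\tilde p)\mapsto(P,\tilde P)$ fixes the origin and is $C^1$ close to the identity on $\cD(0,\frac52)$. We use it as a change of variables in Cauchy's formula for the coefficient.

Deform each of the variables $1-P$ and $1-\tilde P$ from the circle of radius $\frac12$ to the circle of radius $2$ together with the two sides of the cut $[1,2]$. The parts on which one variable lies on the outer circle contribute $O((2/3)^{k/2})$. The remaining part, with $P=-t$ and $\tilde P=-\tilde t$, is
\[
\frac1{\pi^2}\int_0^1\!\!\int_0^1\frac{(1+O(\epsilon))\,e^{O(\epsilon)k(t+\tilde t)}}{\sqrt{t\tilde t}\,\big((1+t)(1+\tilde t)\big)^{k/2+1}}\,dt\,d\tilde t=\frac2{\pi k}\big(1+O(\epsilon)+o(1)\big).
\]
The coefficient is real, and the lemma follows.
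\end{proof}

\begin{lemma}[Harmonic measure between lenses]\label{lens}
Let $r_1>r_2>r_3$, and put $d=\log(r_1/r_2)$, $d'=\log(r_2/r_3)$. At every point of $\partial\DD_{r_2}$, the harmonic measure of $\partial\DD_{r_3}$ in $\DD_{r_1}\setminus\overline\DD_{r_3}$ is
\[
\frac d{d+d'}+O\Big(\frac\kappa{1+d+d'}\Big).
\]
\end{lemma}
\begin{proof}
The curve $\partial\DD_r$ is given by $\log|z|=\log r+\ell(\arg z)$, where $\ell(\theta)=-\operatorname{arcsinh}(\kappa|\sin\theta|)$ is $\kappa$-Lipschitz and bounded by $\kappa$. In the variable $\log z$, the domain is a strip of width $d+d'$ between two translates of this graph. Harmonic measure decays exponentially along the strip, on the scale $d+d'$. So if the pole has argument $\theta_0$, the integral of $\ell-\ell(\theta_0)$ against harmonic measure is $O(\kappa\min(1,d+d'))$. Now integrate the harmonic function $\log|z|$, and divide by $d+d'$.
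\end{proof}

\begin{thebibliography}{BKM}
\bibitem[A]{A} S. Angenent, Nonlinear analytic semiflows, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).
\bibitem[BKM]{BKM} I. Blank, M. Korten, and C. Moore, The Hele-Shaw problem as a ``Mesa'' limit of Stefan problems: Existence, uniqueness, and regularity of the free boundary, arXiv:math/0410131.
\bibitem[C1]{C1} L. Caffarelli, The regularity of free boundaries in higher dimensions, Acta Math. 139 (1977).
\bibitem[C2]{C2} L. Caffarelli, The obstacle problem revisited, J. Fourier Anal. Appl. 4 (1998).
\bibitem[CKM]{CKM} C. Collins, I. Kim, and S. Munoz, Space-time geometry of Hele-Shaw flow, arXiv:2608.16509.
\bibitem[FRS]{FRS} A. Figalli, X. Ros-Oton, and J. Serra, Generic regularity of free boundaries for the obstacle problem, Publ. Math. IH\'ES 132 (2020).
\bibitem[FS]{FS} A. Figalli and J. Serra, On the fine structure of the free boundary for the classical obstacle problem, Invent. Math. 215 (2019).
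\bibitem[FrS]{FrS} F. Franceschini and J. Serra, Free boundary partial regularity in the thin obstacle problem, Comm. Pure Appl. Math. 77 (2024).
\bibitem[FZ]{FZ} F. Franceschini and W. Zato\'n, $C^\infty$ partial regularity of the singular set in the obstacle problem, arXiv:2102.00923.
\bibitem[Hu]{Hu} Y. Hu, Generic regularity for the classical obstacle problem in dimension six, arXiv:2612.20733.
\bibitem[Ki]{Ki} S. Kim, Generic regularity for the classical obstacle problem in dimension five, arXiv:2611.39276.
\bibitem[KN]{KN} D. Kinderlehrer and L. Nirenberg, Regularity in free boundary problems, Ann. Scuola Norm. Sup. Pisa 4 (1977).
\bibitem[Ko]{Ko} V. A. Kondrat'ev, Boundary value problems for elliptic equations in domains with conical or angular points, Trudy Moskov. Mat. Obshch. 16 (1967).
\bibitem[Kr]{Kr} B. Krummel, Constant frequency and the higher regularity of branch sets, preprint (2014).
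\bibitem[MP]{MP} V. Maz'ya and B. Plamenevskii, Estimates in $L_p$ and in H\"older classes and the Miranda--Agmon maximum principle for solutions of elliptic boundary value problems in domains with singular points on the boundary, Math. Nachr. 81 (1978).
\bibitem[M]{M} R. Monneau, On the number of singularities for the obstacle problem in two dimensions, J. Geom. Anal. 13 (2003).
\bibitem[Mo]{Mo} J. Moser, Convergent series expansions for quasi-periodic motions, Math. Ann. 169 (1967).
\bibitem[PSU]{PSU} A. Petrosyan, H. Shahgholian, and N. Uraltseva, Regularity of Free Boundaries in Obstacle-Type Problems, Amer. Math. Soc., 2012.
\bibitem[S1]{S1} M. Sakai, Regularity of a boundary having a Schwarz function, Acta Math. 166 (1991).
\bibitem[S2]{S2} M. Sakai, Regularity of free boundaries in two dimensions, Ann. Scuola Norm. Sup. Pisa 20 (1993).
\bibitem[Sch]{Sch} D. Schaeffer, Some examples of singularities in a free boundary, Ann. Scuola Norm. Sup. Pisa 4 (1977).
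\bibitem[Si]{Si} L. Simon, Isolated singularities of extrema of geometric variational problems, Lecture Notes in Math. 1161, Springer, 1985.
\end{thebibliography}

\end{document}
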